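\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title{Damped Thurston Rigidity and the\\ Fatou-Shishikura Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Fatou-Shishikura Inequality compares two counts attached to a rational map
$f:\PP\to\PP$ of degree $D>1$: that of its nonrepelling cycles and Herman
rings, and that of its critical orbits. It does not say which orbit belongs to
which cycle. We show that the inequality comes from a matching, in which each
object counted is approached by a critical orbit of its own.

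Two infinite forward orbits have the same \emph{tail} if they intersect, and
$\delta(f)$ denotes the number of tails of infinite critical orbits. A tail
\emph{accumulates on} a set $\Gamma$ if all of $\Gamma$ lies in its
$\omega$-limit set. The first return map of a parabolic cycle has a normal form
\[
\zeta\mapsto\rho(\zeta+\zeta^{N+1}+\alpha\zeta^{2N+1})+O(\zeta^{2N+2}),
\]
with $\rho$ a primitive $n$-th root of unity and $N=\nu n$. Put
$\beta=\frac{N+1}{2}-\alpha$. Epstein \cite{Ep} gives a cycle
$\langle x\rangle$ the weight
\[
\gamma_{\langle x\rangle}=\begin{cases}
0&\text{if it is repelling or superattracting,}\\
1&\text{if it is attracting or irrationally indifferent,}\\
\nu&\text{if it is parabolic and }\Re\beta>0,\\
\nu+1&\text{if it is parabolic and }\Re\beta\le0,
\end{cases}
\]
and proves that the sum $\gamma(f)$ of these weights is at most $\delta(f)$.

A \emph{rotation domain} is a Siegel disk or a Herman ring. By a \emph{rotation
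set} we mean any of the following subsets of the Julia set $J(f)$.
\begin{itemize}
\item A \emph{Cremer cycle}.
\item A \emph{rotation boundary}: the boundary of a cycle of Siegel disks, or
one of the two boundaries of a cycle of Herman rings. The latter is obtained by
choosing an end of one ring, following it around the cycle, and taking the
union of the corresponding boundary components. The two choices always count as
two rotation sets.
\item A cycle of \emph{smooth degenerate rings}: the orbit of a $C^1$ Jordan
curve in $J(f)$ on which some iterate of $f$ is topologically conjugate to an
irrational rotation, no curve of the orbit being a boundary component of a
rotation domain. Round circles are allowed.
\end{itemize}

\begin{theorem}\label{rat}
Let $f$ be a rational map of degree $D>1$. One can assign
\begin{itemize}
\item to each attracting or parabolic cycle $\langle x\rangle$, a set of
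$\gamma_{\langle x\rangle}$ infinite critical tails converging to it, and
\item to each rotation set, an infinite critical tail accumulating on it,
\end{itemize}
so that no tail is used twice.
\end{theorem}

Write $h(f)$ for the number of cycles of Herman rings and $e(f)$ for the number
of cycles of smooth degenerate rings. An orbit in the Fatou set has no limit
point in $J(f)$ other than a parabolic point, so the tails assigned to rotation
sets lie in $J(f)$.

\begin{corollary}\label{count}
For every rational map of degree $D>1$,
\[
\gamma(f)+2h(f)+e(f)\le\delta(f)\le 2D-2 .
\]
Moreover, the number of irrationally indifferent cycles plus $2h(f)+e(f)$ is at
most the number of infinite critical tails in $J(f)$.
\end{corollary}

The coefficient of $e(f)$ cannot be increased: for suitable $t$ the unit circle
is a smooth degenerate ring of $e^{2\pi it}z^2(z-3)/(1-3z)$, a map with
$\delta=1$ (see \cite{Y2}).

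The argument requires neither finite degree nor finitely many singular values.
Let $f:W\to\PP$ be either rational of degree $D>1$, with $W=\PP$, or
transcendental meromorphic, with $W=\CC$. Let $S(f)$ be the closure of the set
of critical and asymptotic values. A \emph{singular orbit} is the forward orbit
of a point of $S(f)$, and a set $X$ is \emph{forward invariant} if
$f(X\cap W)\subseteq X$. Rotation sets are defined as before; boundaries are
taken in $\PP$, and degenerate rings are required to lie in $W$.

\begin{theorem}\label{gen}
Let $f$ be as above, and let $X\subseteq\PP$ be a closed forward invariant set,
possibly empty, such that $S(f)-X$ is finite. Then each rotation set not
contained in $X$ can be assigned the tail of an infinite singular orbit which
avoids $X$ and accumulates on it, so that no tail is used twice.
\end{theorem}

If the accumulation points of $S(f)$ lie in attracting basins, we may take for
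$X$ the closure of the orbit of a small compact neighborhood of them. This set
misses $J(f)$, so we obtain:

\begin{corollary}
Let $f$ be transcendental meromorphic, and suppose that $S(f)$ is finite or,
more generally, accumulates only in attracting basins. Then $f$ has finitely
many rotation sets, and they can be assigned distinct singular tails which
accumulate on them.
\end{corollary}

Fatou showed that attracting and parabolic cycles attract critical orbits, and
these orbits are automatically distinct for distinct cycles. The extra orbit
when $\Re\beta\le0$ is due to Buff and Epstein \cite{BE}. Thus the first item of
Theorem~\ref{rat} is known, and what is new is the second. Shishikura \cite{Sh}
proved the sharp bound $2D-2$, counting each cycle of Herman rings twice, and
Epstein \cite{Ep} replaced critical points by tails in the count of cycles. The
strongest count known to us is McQuillan's \cite{McQ}. He bounds the number of
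irrationally indifferent cycles plus $2h(f)$ by the smaller of two quantities:
the number of critical points with infinite orbit in $J(f)$, and the number of
tails in $J(f)$ plus the number of Herman ring cycles which capture a critical
orbit. Corollary~\ref{count} removes this last correction term and adds $e(f)$
on the other side. It also contains Yang's theorem \cite{Y1} that a Herman ring
requires two infinite critical tails in $J(f)$. Eremenko \cite{Er} has asked
whether degenerate rings are finite in number, and Corollary~\ref{count} settles
this for $C^1$ curves; smooth examples other than circles were constructed in
\cite{Y2}.

These counts do not locate the orbits. Ma\~n\'e \cite{Ma} proved that every
Cremer point and every boundary component of a rotation domain is accumulated by
a recurrent critical orbit, but one orbit might serve for several of them.
Distinct orbits were found for polynomials by Kiwi \cite{Ki} and by Blokh,
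Childers, Levin, Oversteegen and Schleicher \cite{BCLOS}, and for certain entire
maps by Benini and Fagella \cite{BF}. Those proofs separate the cycles by
periodic rays, which a general rational or meromorphic map does not have. For
polynomials they give more than we do: by \cite{BCLOS}, the critical points
assigned to irrationally indifferent cycles may be taken recurrent. We have not
been able to prove this for rational maps, nor to dispense with the smoothness
of degenerate rings.

Our proof follows Epstein's in playing a dimension count against the contraction
of mass by the pushforward $f_*$ of quadratic differentials. To ignore the
orbits which do not accumulate on a given family of rotation sets, we allow
arbitrary integrable singularities on their closures. The spaces then become
infinite dimensional, and the dimension count is no longer available for
$I-f_*$. It is available, as an index computation, for the damped operator
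$I-\lambda f_*$ with $\lambda<1$, and a form of Epstein's Balance Principle
provides enough compactness to let $\lambda\to1$. Hall's Marriage Theorem then
produces the matching. Resolvents of $f_*$ go back to Levin, Sodin and Yuditskii
\cite{LSY}. For degenerate rings we use the automorphic measures of Douady and
Yoccoz \cite{DY}; Cauchy transforms of such measures have been studied in
connection with $f_*$ by Levin \cite{Le} and by Makienko and Cabrera \cite{MC}.

\section{Damping, Index and Matching}\label{index}

From now on $f:W\to\PP$ is as in Theorem~\ref{gen}. We use three standard facts
\cite{Be,Mi}: the set $J(f)$ is perfect; repelling cycles are dense in it; and
in a periodic Fatou component which is not a rotation domain, all orbits of the
first return map converge to one point.

\begin{lemma}\label{indec}
A rotation set which lies in a finite union of closed forward invariant sets
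lies in one of them. A cycle of smooth degenerate rings contains no other
rotation set.
\end{lemma}

\begin{proof}
For the first assertion it suffices to find in each rotation set $\Gamma$ a
point with dense orbit. Only a rotation boundary
$\Gamma=\Gamma_0\cup\dots\cup\Gamma_{p-1}$ needs an argument. Let $h_0$ be a
linearizing parametrization of the first domain, with the unit circle
corresponding to $\Gamma_0$, and let $h_j=f^j\circ h_0$. These univalent maps
have finite radial limits $h_j^*(t)$ for almost every angle $t$ (see \cite{Po}).
Almost everywhere, $f\circ h_j^*=h_{j+1}^*$ and $h_p^*(t)=h_0^*(t+t_0)$, where
$t_0$ is the irrational rotation angle. Each $\Gamma_j$ is a nondegenerate
continuum, so its points are regular for the Dirichlet problem. Hence every open
disk meeting $\Gamma_j$ has positive harmonic measure in $\Gamma_j$, that is,
its preimage under $h_j^*$ has positive length. By ergodicity of the rotation
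the orbit of $h_0^*(t)$ is dense in $\Gamma$ for almost every $t$.

A cycle of degenerate rings is a minimal set, so any rotation set inside it is
all of it. Such a set is not a Cremer cycle, and by definition it is not a
rotation boundary.
\end{proof}

For a measurable quadratic differential $q$ on $\PP$, let $|q|$ be its area form
and $\|q\|=\int|q|$. The pushforward is
\[
(f_*q)(w)=\sum_{f(z)=w}\frac{q(z)}{f'(z)^2},
\]
and $f_*|q|$ is the same sum with each term replaced by its modulus. Thus
$|f_*q|\le f_*|q|$ and $\int_Ef_*|q|=\int_{f^{-1}(E)}|q|$, so that
$\|f_*q\|\le\|q\|$. We write $\nabla_f=I-f_*$.

For closed $E\subseteq\PP$, let $\QQ(E)$ be the Banach space of integrable
differentials on $\PP$ which are holomorphic off $E$. At an isolated point of
$E$ they have at worst a simple pole. Over a disk disjoint from $S(f)$ we have
$f_*q=\sum\psi^*q$, summed over the inverse branches $\psi$. The sum converges
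in $L^1$ when $q$ is integrable, so
\begin{equation}\label{push}
f_*\QQ(E)\subseteq\QQ(E')\qquad
\text{whenever $E'$ is closed and contains $f(E\cap W)\cup S(f)$.}
\end{equation}

Let $X$ be as in Theorem~\ref{gen}, and let $\delta(f,X)$ be the number of tails
of infinite singular orbits which avoid $X$. Fix a finite family $\FF$ of
rotation sets not contained in $X$, and let $K$ be the union of the degenerate
rings in $\FF$. By minimality, the members of $\FF$ which are Cremer cycles or
cycles of degenerate rings are disjoint from $X$ and from each other. For the
next two propositions we assume that
\begin{equation}\label{clean}
\text{no singular orbit meets $K$.}
\end{equation}
On each of the $\delta(f,X)$ tails, choose a point which is a strict forward
image of every singular value having that tail, and let $T$ be the set of these
points. Let $A$ consist of the Cremer cycles in $\FF$, together with all points
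outside $X$ that are visited by a singular orbit before it reaches $T$; an orbit
which never reaches $T$ is finite or enters $X$. Then $A$ is finite, the sets
$X$, $A$, $T$ and $K$ are pairwise disjoint, and
\begin{equation}\label{AT}
f(A\cap W)\cup S(f)\subseteq X\cup A\cup T,\qquad \#T=\delta(f,X).
\end{equation}

A \emph{collar} of a rotation boundary $\Gamma$ is the cycle $U_\Gamma$ of open
annuli lying between $\Gamma$ and a cycle of invariant circles in the rotation
domains. Let $\varpi_\Gamma$ be the differential which equals $d\zeta^2/\zeta^2$
on these annuli, in linearizing coordinates, and vanishes elsewhere. It is
integrable, and $f_*\varpi_\Gamma=\varpi_\Gamma$. In Section~\ref{local} we
attach a model differential to each member of $\FF$:

\begin{proposition}\label{models}
There are a closed forward invariant set $Y\supseteq X$ with at least three
points, disjoint from $T$, from $K$ and from the Cremer cycles in $\FF$, and
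differentials $\sigma_\Gamma$ for $\Gamma\in\FF$, with the following properties.
\begin{itemize}
\item If $\Gamma$ is a Cremer cycle then $\sigma_\Gamma$ is rational and has the
form $(1+O(\zeta))\,d\zeta^2/\zeta^2$ at each point of $\Gamma$. Its other poles
are simple and lie in $Y$.
\item If $\Gamma$ is a cycle of degenerate rings then
$\sigma_\Gamma\in\QQ(Y\cup\Gamma)$. The distribution $\dbar\sigma_\Gamma$ is
nonzero near each curve of $\Gamma$, while $f^*\sigma_\Gamma-\sigma_\Gamma$ is
holomorphic near $\Gamma$.
\item If $\Gamma$ is a rotation boundary then $\Gamma\not\subseteq Y\cup K$ and
$\sigma_\Gamma\in\QQ(Y)$. There is a collar $U_\Gamma$ disjoint from $Y$ such
that $\|\sigma_\Gamma-\varpi_\Gamma\|<\|\varpi_\Gamma\|$, and these collars are
pairwise disjoint.
\end{itemize}
In every case $\nabla_f\sigma_\Gamma\in\QQ(Z\cup T)$, where $Z=Y\cup A$.
\end{proposition}

By (\ref{push}) and (\ref{AT}), $f_*$ maps $\QQ(Z)$ into $\QQ(Z\cup T)$. For
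$a\in\CC^\FF$ write $\sigma_a=\sum a_\Gamma\sigma_\Gamma$. The main step, proved
in Section~\ref{global}, is a damped form of Infinitesimal Thurston Rigidity:

\begin{proposition}\label{rigid}
For all $\lambda<1$ sufficiently close to $1$, the linear map
\[
\CC^\FF\oplus\QQ(Z)\to\QQ(Z\cup T),\qquad
(a,r)\mapsto\lambda\nabla_f\sigma_a+(I-\lambda f_*)r
\]
is injective.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{gen}]
We first show that
\begin{equation}\label{ineq}
\#\{\text{rotation sets not contained in }X\}\le\delta(f,X).
\end{equation}
Suppose that a cycle $\Gamma\not\subseteq X$ of smooth degenerate rings meets a
singular orbit. That orbit is infinite and avoids $X$. Replacing $X$ by
$X\cup\Gamma$ therefore lowers the right side of (\ref{ineq}) by at least one,
while by Lemma~\ref{indec} it removes exactly one rotation set from the left.
By induction on $\delta(f,X)$ we may assume that there is no such $\Gamma$. Then
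(\ref{clean}) holds for every finite family $\FF$ of rotation sets not contained
in $X$.

For $0\le\lambda<1$, the operator $I-\lambda f_*:\QQ(Z)\to\QQ(Z\cup T)$
satisfies $\|(I-\lambda f_*)r\|\ge(1-\lambda)\|r\|$, so it is injective with
closed image. The index of a semi-Fredholm operator is constant along a
norm-continuous path \cite[IV.5]{Ka}, so the codimension of the image does not
depend on $\lambda$. At $\lambda=0$ it is $\dim\QQ(Z\cup T)/\QQ(Z)$. This equals
$\#T$, because each $t\in T$ is the pole of an integrable rational differential
whose three other poles lie in $Y$. By Proposition~\ref{rigid}, the space
$\CC^\FF$ injects into the cokernel when $\lambda$ is near $1$. Thus
$\#\FF\le\#T$, which proves (\ref{ineq}).

In particular there are only finitely many rotation sets to be matched. Let
$\FF$ be any family of them. For each of the $\delta(f,X)$ tails which
accumulates on no member of $\FF$, add to $X$ the closure of an orbit with that
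tail, and call the result $X'$. A rotation set contained in the closure of an
infinite orbit lies in its $\omega$-limit set: a Cremer cycle is disjoint from
the orbit, and the other rotation sets have no isolated points. So by
Lemma~\ref{indec} no member of $\FF$ lies in $X'$, and (\ref{ineq}) gives
\[
\#\FF\le\delta(f,X')\le
\#\{\text{tails which avoid $X$ and accumulate on some member of }\FF\}.
\]
This is the hypothesis of Hall's Marriage Theorem, whose conclusion is the
required assignment.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rat}]
Apply Theorem~\ref{gen} with $X=\varnothing$. A tail converging to an attracting
or parabolic cycle accumulates on no rotation set and converges to no other
cycle. It remains to see that such a cycle attracts at least
$\gamma_{\langle x\rangle}$ tails.

An attracting cycle with nonzero eigenvalue attracts an infinite critical orbit,
and so does each of the $\nu$ cycles of petals of a parabolic cycle \cite{Mi}.
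Suppose that a parabolic cycle of period $p$ attracts only $\nu$ tails. The map
$g=f^{pn}$ is the first return map of each of the $N$ components of the
immediate basin at $x$, so that basin contains exactly $N$ grand orbit classes
of critical points of $g$. In this situation Buff and Epstein \cite{BE} prove
that $\Re\left(\frac{N+1}{2}-\iota\right)>N/\pi^2$, where $\iota$ is the residue
of $dz/(z-g(z))$ at $x$. Since $\frac{N+1}{2}-\iota=\beta/n$, we have
$\Re\beta>0$ and $\gamma_{\langle x\rangle}=\nu$.
\end{proof}

\section{Local Considerations}\label{local}

We now prove Proposition~\ref{models}. The model for a rotation boundary comes
from Bers' approximation theorem \cite{Bs}. We include the proof, by Ahlfors'
mollifier \cite{Ah}, because we need approximation in the norm of the whole
sphere.

\begin{lemma}\label{bers}
Let $U_\Gamma$ be a collar of a rotation boundary, bounded by $\Gamma$ and a
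cycle of circles $C_\Gamma$. Then $\varpi_\Gamma$ is an $L^1$-limit of rational
differentials whose poles are simple and lie on $C_\Gamma$ or on repelling
cycles.
\end{lemma}

\begin{proof}
By the Hahn-Banach Theorem it suffices to show that a bounded Beltrami
differential $\mu$ annihilating these rational differentials also annihilates
$\varpi_\Gamma$. Take a coordinate in which $0,1,\infty$ are among the permitted
poles. The vector field with coefficient
\[
v(z)=-\frac1\pi\int\frac{z(z-1)\,\mu(w)}{w(w-1)(w-z)}\,|dw|^2
\]
satisfies $\dbar v=\mu$ and has modulus of continuity $O(s\log\frac1s)$ on the
sphere. It vanishes at all permitted poles, hence on
$C_\Gamma\cup J(f)\supseteq\partial U_\Gamma$. Let $d$ be the spherical distance
to $\partial U_\Gamma$, scaled so that $d<1/e$, and on $U_\Gamma$ put
\[
\chi_k=\min\left(1,\max\left(0,\,2-\tfrac1k\log\log\tfrac1d\right)\right).
\]
These Lipschitz functions have compact support in $U_\Gamma$ and tend to $1$. As
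$|v|=O(d\log\frac1d)$ and $|\dbar\chi_k|\le(kd\log\frac1d)^{-1}$,
\[
\Big|\int\chi_k\,\mu\,\varpi_\Gamma\Big|
=\Big|\int v\,\varpi_\Gamma\,\dbar\chi_k\Big|=O(1/k).
\]
Hence $\int\mu\,\varpi_\Gamma=0$.
\end{proof}

In the rational case, choose the coordinate $z$ so that $K$ and the Cremer
cycles in $\FF$ lie in $\CC$. In the transcendental case they already do.

\begin{lemma}\label{auto}
Each cycle $\Gamma\in\FF$ of degenerate rings carries a finite complex measure
$m$, nonzero on each of its curves, such that
\begin{equation}\label{autom}
\int\frac{g\circ f}{f'}\,dm=\int g\,dm\qquad\text{for all continuous $g$.}
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{clean}) there is no critical point on $\Gamma$. So $\Gamma$ is a finite
disjoint union of $C^1$ curves, and $f$ is a uniquely ergodic diffeomorphism of
it. Therefore $\frac1k\log|(f^k)'|$ converges uniformly on $\Gamma$ to a
constant. The constant is $0$, since $\int_\Gamma|(f^k)'|\,|dz|$ is the length
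of $\Gamma$ for all $k$.

Consider the continuous self-map of the probability measures on $\Gamma$ given
by dividing by $|f'|$, pushing forward and normalizing. By the
Schauder-Tychonoff Theorem it has a fixed point $m_0$. Thus for some $\Lambda>0$,
\[
\int\frac{g\circ f}{|f'|}\,dm_0=\Lambda\int g\,dm_0
\qquad\text{for all continuous $g$,}
\]
and $m_0$ charges every curve of the cycle. Iteration gives
$\Lambda^k=\int|(f^k)'|^{-1}dm_0$, so $\Lambda=1$. Orient the curves so that $f$
preserves orientation, and regard the unit tangent $\tau$ as a complex-valued
function. Then $\tau\circ f=\tau f'/|f'|$, so $m=m_0/\tau$ satisfies
(\ref{autom}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{models}]
Let $\Gamma\in\FF$ be a rotation boundary. Any neighborhood of a point of
$\Gamma$ meets all invariant circles sufficiently near the corresponding end:
follow a short segment from a point of the domain until it first reaches the
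boundary. Moreover, if $X$ meets an invariant circle then it contains the whole
cycle of that circle. Since $\Gamma\not\subseteq X$, every sufficiently thin
collar of $\Gamma$ is disjoint from $X$. Choose such collars $U_\Gamma$ so that
the sets $U_\Gamma\cup C_\Gamma$ are pairwise disjoint and miss $T$. Using
Lemma~\ref{bers}, choose $\sigma_\Gamma$ with
$\|\sigma_\Gamma-\varpi_\Gamma\|<\|\varpi_\Gamma\|$.

Let $P$ be a cubic polynomial whose roots are three repelling periodic points.
Let $Y$ be the union of $X$, the circles $C_\Gamma$, and the finitely many
repelling cycles which contain a root of $P$ or a pole of one of these
$\sigma_\Gamma$. Then $Y$ has the required disjointness properties, and
Lemma~\ref{indec} shows that no rotation boundary in $\FF$ lies in $Y\cup K$.
For rotation boundaries, $\nabla_f\sigma_\Gamma\in\QQ(Z\cup T)$ by (\ref{push}).

If $\Gamma$ is a Cremer cycle, put
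\[
\sigma_\Gamma=\sum_{x\in\Gamma}\frac{P(x)\,dz^2}{P(z)(z-x)^2}.
\]
Let $\phi$ be the local inverse of $f$ along $\Gamma$. The leading coefficient
of a double pole does not depend on the coordinate, so
$\phi^*\sigma_\Gamma-\sigma_\Gamma$ has at worst simple poles on $\Gamma$. The
other preimages contribute finite mass to $f_*\sigma_\Gamma$. Hence
$\nabla_f\sigma_\Gamma$ is integrable, and by (\ref{AT}) it is holomorphic off
$Z\cup T$.

If $\Gamma$ is a cycle of degenerate rings, take $m$ from Lemma~\ref{auto} and
put
\[
\sigma_\Gamma=\left(\int\frac{P(w)\,dm(w)}{P(z)(z-w)}\right)dz^2 .
\]
By Fubini's Theorem $\sigma_\Gamma\in\QQ(Y\cup\Gamma)$, and near $\Gamma$ we have
$\dbar\sigma_\Gamma=\pi m$. The map $f$ is injective on a neighborhood of
$\Gamma$. Let $g$ be a test function supported near $\Gamma$, and let
$\tilde g=(g\circ f)/f'$ on that neighborhood. A change of variable and
(\ref{autom}) give
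\[
\int f^*\sigma_\Gamma\cdot\dbar\tilde g=\int\sigma_\Gamma\cdot\dbar g
=-\pi\int g\,dm=-\pi\int\tilde g\,dm .
\]
So $\dbar(f^*\sigma_\Gamma)=\pi m$ near $\Gamma$, and
$f^*\sigma_\Gamma-\sigma_\Gamma$ is holomorphic there by Weyl's Lemma. The same
then holds for $\phi^*\sigma_\Gamma-\sigma_\Gamma$, where $\phi$ is the local
inverse along $\Gamma$. Over a small disk centered on $\Gamma$, all other
inverse branches avoid $Y\cup\Gamma$, so their contribution to
$f_*\sigma_\Gamma$ is holomorphic. Hence $\nabla_f\sigma_\Gamma$, which lies in
$\QQ(Z\cup T\cup\Gamma)$ by (\ref{push}), lies in $\QQ(Z\cup T)$.
\end{proof}

\section{Global Considerations}\label{global}

It remains to prove Proposition~\ref{rigid}. If $(a,r)$ lies in the kernel of
the map considered there, then $\sigma=\sigma_a$ and $q=\sigma+r$ satisfy
\begin{equation}\label{damped}
q=\lambda f_*q+(1-\lambda)\sigma .
\end{equation}
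The mass lost to cancellation on the right side has density
\[
\Delta=\lambda f_*|q|+(1-\lambda)|\sigma|-|q|\ge0 .
\]
At the points of the Cremer cycles in $\FF$, choose local coordinates $\zeta$ in
which $|f'|=1$ along the cycles. Let $B_\varepsilon$ be the union of the disks
$|\zeta|<\varepsilon$; it is empty if there are no such cycles. The next lemma
adapts Epstein's Balance Principle to (\ref{damped}).

\begin{lemma}\label{balance}
Let $\sigma$ be the sum of some $\sigma_a$ and an integrable differential. If
$q-\sigma$ is integrable and {\rm(\ref{damped})} holds, then
\[
\int\Delta=(1-\lambda)\int(|\sigma|-|q|).
\]
\end{lemma}

\begin{proof}
Let $B'_\varepsilon$ be the image of $B_\varepsilon$ under the local inverse of
$f$ along the cycles. Then
\[
\int_{\PP-B_\varepsilon}(f_*|q|-|q|)
=\int_{B_\varepsilon-B'_\varepsilon}|q|-\int_{B'_\varepsilon-B_\varepsilon}|q|
-\int_{f^{-1}(B_\varepsilon)-B'_\varepsilon}|q| .
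\]
The first two domains on the right lie in annuli
$|\zeta|=\varepsilon+O(\varepsilon^2)$, where a double pole has mass
$O(\varepsilon)$. The third avoids a fixed neighborhood of the cycles and
decreases to a countable set. So all three integrals tend to $0$ with
$\varepsilon$. Now integrate
$\Delta=\lambda(f_*|q|-|q|)+(1-\lambda)(|\sigma|-|q|)$ over
$\PP-B_\varepsilon$ and let $\varepsilon\to0$, noting that $\Delta\ge0$ and that
$\big||\sigma|-|q|\big|\le|q-\sigma|$ is integrable.
\end{proof}

Suppose that Proposition~\ref{rigid} fails. Then there are $\lambda_k\nearrow1$
and nonzero elements $(a_k,r_k)$ of the corresponding kernels. Since
$I-\lambda_kf_*$ is injective, $a_k\ne0$. After scaling and passing to a
subsequence we may assume that $a_k\to a\ne0$. Write $\sigma_k=\sigma_{a_k}$ and
$q_k=\sigma_k+r_k$, and let $\Delta_k$ be the corresponding density. The open
set
\[
\Omega=\PP-(Y\cup K)
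\]
satisfies $f^{-1}(\Omega)\subseteq\Omega$.

\begin{lemma}\label{limit}
We have $\int_{B_\varepsilon}|r_k|=O(\varepsilon)$ uniformly in $k$. Along a
subsequence, $r_k$ converges locally uniformly on $\PP-Z$ to a differential $r$
which is integrable there. The limit $q=\sigma_a+r$ is meromorphic on $\Omega$,
and there is a locally constant function $\theta:f^{-1}(\Omega)\to[0,1]$ with
\begin{equation}\label{weights}
q=\theta f^*q\ \text{ on }f^{-1}(\Omega),\qquad
\sum_{f(z)=w}\theta(z)\le1\ \text{ for }w\in\Omega-(A\cup T).
\end{equation}
We take $\theta=0$ over any component of $\Omega$ on which $q\equiv0$.
\end{lemma}

\begin{proof}
For small $\varepsilon$, the closure of $B_\varepsilon$ meets $Z\cup K$ only in
the centers of its disks. On each disk, $q_k=g(\zeta)\,d\zeta^2/\zeta^2$ and
$\sigma_k=s(\zeta)\,d\zeta^2/\zeta^2$, where $g$ and $s$ are holomorphic and
$g(0)=s(0)$. The mean of $|g|$ over any circle about $0$ is at least $|s(0)|$,
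while $|s(\zeta)|\le|s(0)|+C|\zeta|$ with $C$ independent of $k$. Hence
$\int_{B_\varepsilon}(|\sigma_k|-|q_k|)\le C'\varepsilon$, and
Lemma~\ref{balance} gives
\[
0\le\frac{1}{1-\lambda_k}\int\Delta_k
\le C'\varepsilon+\int_{\PP-B_\varepsilon}|\sigma_k|
-\int_{\PP-B_\varepsilon}|q_k| .
\]
It follows that $\int\Delta_k\to0$, and that for each fixed $\varepsilon$ the
masses of $q_k$ and $r_k$ outside $B_\varepsilon$ are bounded. The poles of
$r_k$ at the Cremer points are at worst simple, so the Maximum Principle gives
$|r_k|\le C''|d\zeta|^2/|\zeta|$ on a fixed neighborhood of these points. This
proves the first assertion and shows that $\|r_k\|$ is bounded. Montel's Theorem
and Fatou's Lemma now provide $r$.

Let $V\subseteq\Omega-(A\cup T)$ be a disk, and let $\psi_1,\dots,\psi_\ell$ be
distinct inverse branches of $f$ on $V$. By (\ref{AT}) they take values in
$\Omega-A$. Applying the Triangle Inequality to the remaining terms of
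(\ref{damped}), we find that on $V$
\[
\Delta_k\ge\lambda_k\sum_i|\psi_i^*q_k|
+\Big|q_k-\lambda_k\sum_i\psi_i^*q_k\Big|-|q_k|\ge0 .
\]
In the limit,
\[
\sum_i|\psi_i^*q|+\Big|q-\sum_i\psi_i^*q\Big|=|q|\quad\text{on }V.
\]
If $q\equiv0$ on $V$ then every $\psi_i^*q$ vanishes. Otherwise the meromorphic
functions $\psi_i^*q/q$ are real and nonnegative, hence constant, and their sum
is at most $1$. This gives (\ref{weights}) off the discrete set
$f^{-1}(A\cup T)$, and the identity $q=\theta f^*q$ extends across that set.
\end{proof}

We shall reach a contradiction by showing that $a=0$. The coefficients of Cremer
cycles are the easiest.

\begin{lemma}\label{cremer}
If $\Gamma\in\FF$ is a Cremer cycle then $a_\Gamma=0$. Consequently $\sigma_a$
is integrable, and $q$ is integrable on $\Omega$.
\end{lemma}

\begin{proof}
Otherwise $q$ has a double pole with leading coefficient $a_\Gamma$ at every
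point of $\Gamma$, and (\ref{weights}) forces $\theta=1$ along $\Gamma$. Let $p$
be the period. Near a point of $\Gamma$, write $q=a_\Gamma\eta^2$ with
$\eta=(1+O(\zeta))\,d\zeta/\zeta$. Then $(f^p)^*\eta=\pm\eta$, and comparison of
residues gives the plus sign. So $\exp\int\eta$ is a local coordinate which
linearizes $f^p$, a contradiction.
\end{proof}

The two other kinds of rotation set are handled by the following observation.

\begin{lemma}\label{rot}
Let $V_j$, for $j\in\mathbb Z/p$, be components of $\Omega$, not necessarily
distinct. Suppose that each $V_j$ contains a component $V_j'$ of
$f^{-1}(V_{j+1})$ on which $\theta=1$. Then each $V_j$ lies in a rotation
domain.
\end{lemma}

\begin{proof}
By our convention on $\theta$, we have $q\not\equiv0$ on each $V_j$. By
(\ref{weights}), $f$ is injective on $V_j'$, and $\theta=0$ on the rest of
$f^{-1}(V_{j+1})$.

Suppose that $V_j$ meets $J(f)$. Then it contains a repelling periodic point
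$y$, of period $\ell$ and eigenvalue $\rho$, and the cycle of $y$ lies in
$\Omega$. Near $y$ we have $q=\Theta(f^\ell)^*q$, where $\Theta$ is the product
of the values of $\theta$ along the cycle. None of these values is $0$, since
$q\not\equiv0$ near $y$. Following the cycle backwards, we see that its points
lie in $V'_{j-1},V'_{j-2},\dots$ in turn, so that $\Theta=1$. If $q$ has order
$s$ at $y$, this gives $\rho^{s+2}=1$. But $s\ge-1$ by integrability, and
$|\rho|>1$. Hence $V_j$ lies in the Fatou set.

Since $f$ is a covering over $V_{j+1}-(A\cup T)$, the image $f(V_j')$ contains
this set. Therefore
\[
\int_{V_{j+1}}|q|=\int_{V_j'}|q|\le\int_{V_j}|q|<\infty ,
\]
and going around the cycle shows that equality holds. Thus $V_j'$ has full
measure in $V_j$, and $f^p$ is almost everywhere defined as a self-map of $V_j$
preserving the finite measure $|q|$. By Poincar\'e recurrence, almost every
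point of $V_j$ is recurrent. The Fatou component containing $V_j$ is therefore
periodic, and it can only be a rotation domain.
\end{proof}

\begin{lemma}\label{curve}
If $\Gamma\in\FF$ is a cycle of degenerate rings then $a_\Gamma=0$.
\end{lemma}

\begin{proof}
Let $\Gamma_0,\dots,\Gamma_{p-1}$ be the curves of the cycle, oriented
compatibly with $f$, and put $g=f^p$. Near $\Gamma$, the differential
$q-a_\Gamma\sigma_\Gamma$ is holomorphic. Suppose that $a_\Gamma\ne0$. By
Proposition~\ref{models}, $\dbar q\ne0$ near $\Gamma_0$, whereas $u=g^*q-q$ is
holomorphic near $\Gamma_0$.

A thin one-sided neighborhood of $\Gamma_j$, on the left ($+$) or on the right
($-$), lies in a component $V_j^\pm$ of $\Omega$ and is mapped into
$V_{j+1}^\pm$. So $\theta$ takes a constant value $\theta_j^\pm$ there. With
$\Theta^\pm=\prod_j\theta_j^\pm$, we have on the corresponding side of $\Gamma_0$
\[
q=\Theta^\pm g^*q,\qquad u=(1-\Theta^\pm)\,g^*q,\qquad u=\Theta^\pm g^*u .
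\]
If $u\not\equiv0$, the second identity gives $\Theta^\pm\ne1$. The third gives
$\Theta^+=\Theta^-$, since $u/g^*u$ is meromorphic across $\Gamma_0$. As
$\Gamma_0$ has area zero, $q$ then agrees almost everywhere near $\Gamma_0$ with
a constant multiple of $u$, which contradicts $\dbar q\ne0$.

So $u\equiv0$. Since $\dbar q\neq0$, there is a side, say the left, on which
$q\not\equiv0$. Then $\Theta^+=1$, so $\theta_j^+=1$ for all $j$. By
Lemma~\ref{rot}, a one-sided neighborhood of $\Gamma_0$ lies in a rotation
domain. As $\Gamma_0\subseteq J(f)$, it is a boundary component of that domain,
contrary to the definition of a degenerate ring.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
By Lemmas~\ref{cremer} and~\ref{curve}, the nonzero vector $a$ is supported on
rotation boundaries. Let $U$ be the union of their collars, and put
$\varpi=\sum a_\Gamma\varpi_\Gamma$. Since the collars are disjoint,
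\[
\|\sigma_a-\varpi\|\le\sum|a_\Gamma|\,\|\sigma_\Gamma-\varpi_\Gamma\|
<\sum|a_\Gamma|\,\|\varpi_\Gamma\|=\int_U|\varpi| .
\]
As $f_*\varpi=\varpi$, the pair $(q_k-\varpi,\sigma_k-\varpi)$ also satisfies
(\ref{damped}). Lemma~\ref{balance} gives
$\int(|\sigma_k-\varpi|-|q_k-\varpi|)\ge0$, and therefore
\[
\int_{\PP-B_\varepsilon}|q_k-\varpi|
\le\int_{\PP-B_\varepsilon}|\sigma_k-\varpi|+\int_{B_\varepsilon}|r_k| .
\]
Let $k\to\infty$ and then $\varepsilon\to0$. By Fatou's Lemma and
Lemma~\ref{limit},
\[
\int_U|q-\varpi|\le\|\sigma_a-\varpi\|<\int_U|\varpi| .
\]
Hence $q\not\equiv0$ on some collar $U_\Gamma$.

Let $U_j$, for $j\in\mathbb Z/p$, be the annuli of this collar. They lie in
$\Omega$, and $f$ maps $U_j$ conformally onto $U_{j+1}$. If $\theta_j$ is the
value of $\theta$ on $U_j$ then
\[
\int_{U_j}|q|=\theta_j\int_{U_{j+1}}|q| .
\]
These masses are finite and not all zero, and $\theta_j\le1$, so every
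$\theta_j$ equals $1$. By Lemma~\ref{rot}, the component $V_j$ of $\Omega$
containing $U_j$ lies in the Fatou set. But $\Gamma\not\subseteq Y\cup K$, so
some point $y\in\Gamma$ belongs to $\Omega$. This point is in the closure of
some $U_j$, hence in $V_j$. Since $y\in J(f)$, we have a contradiction.
\end{proof}

\end{document}
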